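\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\bA}{\mathbf A}
\newcommand{\eps}{\varepsilon}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Vol}{\operatorname{Vol}}

\title[The sharp Yamabe bound via instantons]{The Sharp Yamabe Bound for Spherical Three-Space Forms via Instantons and Spectral Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
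We give a short proof of Loren's theorem that the round conformal class maximizes the Yamabe constant on every spherical space form $S^3/\Gamma$, so that
\[
\sigma(S^3/\Gamma)=|\Gamma|^{-2/3}Y(S^3).
\]

The proof compares two estimates for a conformally invariant length of paths of $SU(2)$ connections. Spectral flow and a Hijazi-type inequality bound this length from below by the Yamabe constant. Invariant instantons of charge one on $S^4$ provide paths whose length approaches the volume of the unit three-sphere. Neither Einstein fillings nor Ricci flow is used.
\end{abstract}

\maketitle

\section{Introduction}

On a closed surface, topology determines the total scalar curvature. In dimension $n\ge3$ this integral depends on the metric, and an invariant is extracted from it by a minimax. For a closed manifold $M^n$ one sets
\[
Y(M,[h])=\inf_{g\in[h]}\frac{\int_MR_g\,dV_g}{\Vol(M,g)^{(n-2)/n}},
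\qquad
\sigma(M)=\sup_{[h]}Y(M,[h]).
\]
The first number is the Yamabe constant of the conformal class; see \cite{LP}. The second is the Yamabe invariant of Kobayashi and Schoen \cite{Ko,Sc}. Aubin \cite{Au} showed that it never exceeds the Yamabe constant $Y(S^n)$ of the round sphere. Improving this bound on a manifold of positive scalar curvature is difficult, because the topology must be made to act on every conformal class.

Schoen \cite{Sc} conjectured that the round class is optimal on a spherical space form. Bray and Neves \cite{BN} confirmed this for $\mathbb{RP}^3$ by inverse mean curvature flow. The general three-dimensional case is the following recent theorem of Loren \cite{Lo}.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a nontrivial finite subgroup of $SO(4)$ whose action on $S^3$ is free. Every smooth metric $h$ on $S^3/\Gamma$ satisfies
\[
Y(S^3/\Gamma,[h])\le|\Gamma|^{-2/3}Y(S^3),
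\]
and the round metric gives equality. Hence $\sigma(S^3/\Gamma)=|\Gamma|^{-2/3}Y(S^3)$.
\end{theorem}

Loren fills the lifted conformal class by an equivariant Poincar\'e--Einstein metric on $B^4$ and applies the comparison of Li, Qing, and Shi \cite{LQS} at a fixed point of $\Gamma$. Producing the filling requires a compactness theorem for Einstein metrics, a continuation theory in weighted spaces, and a path of positive-scalar-curvature metrics supplied by Ricci flow \cite{BK}. Mazurowski, Wang, Yao, and Zhou \cite{MWYZ} present an independent proof for lens spaces, also through Poincar\'e--Einstein fillings. They characterize the equality case as well, a question we do not consider.

We prove Theorem~\ref{thm:main} by a different route, on which the metric $h$ stays fixed. Lift it to $S^3$, and consider paths $A(t)$ of equivariant $SU(2)$ connections that run from the trivial connection to a pure gauge $u^{-1}du$, where $u:S^3\to S^3$ commutes with $\Gamma$. Give such a path the length
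\[
\mathcal L(A)=\int\|F_{A(t)}\|_{L^{3/2}}\,\|\dot A(t)\|_{L^3}\,dt .
\]
Both norms are conformally invariant in dimension three. When the Yamabe constant is positive, we show that
\begin{equation}\label{eq:scheme}
|\Gamma|\left(\frac{Y(S^3/\Gamma,[h])}{6}\right)^{3/2}\le\inf_A\mathcal L(A)\le2\pi^2 .
\end{equation}
Since $Y(S^3)=6(2\pi^2)^{2/3}$, this is the required bound.

The first inequality comes from the Dirac operator. The map $u$ has nonzero degree, so some connection on the path admits a harmonic spinor. A Bochner argument then forces large curvature throughout an $L^3$ ball about that connection. The path must enter and leave this ball, and integration gives the sharp constant.

The second inequality comes from the Chern--Simons functional, which increases by $2\pi^2$ along a path with $\deg u=1$. A path solving $\dot A=|F_A|^{-1/2}{*F_A}$ would give equality in H\"older's inequality and have length exactly $2\pi^2$. We do not need to solve this degenerate equation. For a prescribed positive function $n$, the equation $\dot A=n\,{*F_A}$ is the ordinary instanton equation for a metric on $\R\times S^3$. We let $n$ depend on finitely many parameters and use a degree argument to match them with local averages of the curvature. Compactness is immediate: an invariant instanton of charge one on $S^4$ can concentrate only at a pole, and we keep half of its energy in each hemisphere. A weak limit then produces the short paths.

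Several of the ideas have earlier sources. The Bochner argument follows Hijazi \cite{Hi}, with Friedrich's modified connection \cite{Fr} and the refined Kato inequality \cite{CGH}. Lemma~\ref{lem:hijazi} is a nonabelian combination of two Euclidean zero-mode inequalities of Frank and Loss \cite[Theorems~1.1 and~1.2]{FL}. Vafa and Witten \cite{VW} used spectral flow to force small Dirac eigenvalues, and Gursky and LeBrun \cite{GL} used twisted harmonic spinors to bound Yamabe invariants in dimension four. Instantons appear as Chern--Simons gradient lines in Floer's work \cite{Fl}. Invariant instantons and their compactness at small energy go back to Fintushel--Stern, Furuta, and Austin \cite{FS,Fu,Aus}. With \cite{Lo} we share a mod-two continuation from a round solution, here for a different equation. No result of \cite{Lo} or \cite{MWYZ} is used.

\section{Main results and notation}

Put $M=S^3/\Gamma$ and $N=|\Gamma|\ge2$. Fix a smooth metric $h$ on $M$ and let $q$ be its lift to $S^3$. Unless otherwise indicated, norms and integrals on $S^3$ refer to $q$, those on $\R\times S^3$ refer to $dt^2+q$, and $\|\cdot\|_p$ is the norm of $L^p(S^3)$. Lifting a function from $M$ multiplies each integral by $N$. Therefore
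\begin{equation}\label{eq:YGamma}
Y_\Gamma:=N^{2/3}Y(M,[h])
=\inf_{0\ne v\in H^1(S^3)^\Gamma}\frac{\int_{S^3}(8|dv|^2+R_qv^2)}{\|v\|_6^2}.
\end{equation}

Identify $S^3$ and $SU(2)$ with the unit quaternions. Each $\gamma\in\Gamma$ has the form $\gamma x=lxr^{-1}$, with $(l,r)\in S^3\times S^3$ determined up to a common sign. A \emph{connection} on $S^3$ is a one-form $A$ with values in $\operatorname{Im}\HH$. Its curvature and its gauge transforms are
\[
F_A=dA+A\wedge A,\qquad A^g=g^{-1}dg+g^{-1}Ag .
\]
We use the quaternion norm, so that $|A|^2=\sum_i|A_i|^2$ and $|F|^2=\sum_{i<j}|F_{ij}|^2$ in an orthonormal frame.

A connection is \emph{equivariant} if $\gamma^*A=rAr^{-1}$ for all $\gamma\in\Gamma$. A map $u:S^3\to S^3$ is \emph{equivariant} if $u\circ\gamma=\gamma\circ u$ for all $\gamma$; in that case $u^{-1}du$ is an equivariant flat connection. If $A$ and $A'$ are equivariant, the functions $|F_A|$ and $|A-A'|$ are $\Gamma$-invariant.

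An \emph{admissible path} is a family $A(t)$, $a\le t\le b$, of smooth equivariant connections, continuous in $C^\infty$ and absolutely continuous in $L^3$, such that
\[
A(a)=0,\qquad A(b)=u^{-1}du
\]
for some smooth equivariant map $u$. Its length is
\[
\mathcal L(A)=\int_a^b\|F_{A(t)}\|_{3/2}\,\|\dot A(t)\|_3\,dt .
\]
The two halves of \eqref{eq:scheme} are the following statements.

\begin{theorem}[Lower bound for the length]\label{thm:lower}
If $Y_\Gamma>0$, every admissible path satisfies $\mathcal L(A)\ge(Y_\Gamma/6)^{3/2}$.
\end{theorem}

\begin{theorem}[Existence of short paths]\label{thm:upper}
The infimum of $\mathcal L$ over admissible paths is at most $2\pi^2$.
\end{theorem}

Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}. Theorem~\ref{thm:upper}, which needs no assumption on scalar curvature, occupies Sections~\ref{sec:continuation} and~\ref{sec:paths}.

\section{Preliminaries}

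This section states the classical results that we quote, labelled (A)--(F), and derives three consequences.

\subsection{The Chern--Simons functional and the Dirac operator}

Let $\theta=x^{-1}dx$ be the Maurer--Cartan form, and orient $S^3$ so that $d\theta=2\,{*\theta}$ in the round metric $g_{\rm rd}$. The Chern--Simons functional
\begin{equation}\label{eq:cs}
\cs(A)=\int_{S^3}\bigl\langle A\wedge(\tfrac12F_A-\tfrac16A\wedge A)\bigr\rangle
\end{equation}
is independent of the metric and satisfies
\begin{equation}\label{eq:cs-rules}
\frac d{dt}\cs(A)=\int_{S^3}\langle\dot A\wedge F_A\rangle,
\qquad
\cs(A^g)=\cs(A)+2\pi^2\deg g .
\end{equation}
For example, in the round metric $|\theta|^2=3$ and
\begin{equation}\label{eq:model}
F_{s\theta}=2s(1-s)\,{*\theta},\qquad \cs(s\theta)=2\pi^2(3s^2-2s^3).
\end{equation}

Let $D_A$ be the Dirac operator of $q$ twisted by $A$, acting on spinors with values in $\HH=\mathbb C^2$. Clifford multiplication by a unit vector is skew-adjoint with square $-1$. We have
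\begin{equation}\label{eq:dirac}
D_{A+a}=D_A+\sum_ie_i\otimes a_i,
\qquad
D_A^2=\nabla^*\nabla+\frac{R_q}4+\sum_{i<j}e_ie_j\otimes(F_A)_{ij},
\end{equation}
the second identity being the Lichnerowicz formula. Each sum has three terms, so their pointwise operator norms are at most $\sqrt3\,|a|$ and $\sqrt3\,|F_A|$, respectively.

\begin{itemize}
\item[(A)] \emph{Spectral flow} \cite[\S7]{APS}. Along a $C^\infty$-continuous path of connections from $0$ to $u^{-1}du$, the spectral flow of $D_A$ is $\pm\deg u$. In particular, if $\deg u\ne0$, one of these operators has a nontrivial kernel.
\end{itemize}

The following well-known fact shows that (A) applies to every admissible path.

\begin{lemma}[Equivariant degree]\label{lem:degree}
A smooth equivariant map $u$ has $\deg u\equiv1\pmod N$. In particular $\deg u\ne0$.
\end{lemma}

\begin{proof}
The map descends to $M$. Deform the quotient map until its fixed points are nondegenerate, and lift the homotopy. The fixed points of the resulting equivariant map form free $\Gamma$-orbits, and the index is constant on each orbit. Hence $N$ divides the Lefschetz number $1-\deg u$.
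\end{proof}

\subsection{Connections with curvature in $L^{3/2}$}

\begin{itemize}
\item[(B)] \emph{Uhlenbeck's gauge theorem} \cite[Theorem~1.3]{U}. There are $\eps_0,C>0$ such that, for every smooth connection $A$ on the closed Euclidean unit three-ball with $\|F_A\|_{L^{3/2}}\le\eps_0$, some gauge transformation $g$, smooth in the interior, satisfies $\|A^g\|_{W^{1,3/2}}\le C\|F_A\|_{L^{3/2}}$.
\end{itemize}

By conformal invariance, (B) applies with the same $\eps_0$ on every round ball in $S^3$. Recall that $W^{1,3/2}$ embeds in $L^3$, and compactly in $L^2$. Our first consequence is an inequality of \L ojasiewicz type.

\begin{lemma}[Curvature controls Chern--Simons]\label{lem:loj}
There is $\kappa=\kappa(q)>0$ such that every smooth connection on $S^3$ satisfies
\[
\|F_A\|_{3/2}^{3/2}\ge\kappa\,\dist\bigl(\cs(A),2\pi^2\Z\bigr)^{3/4}.
\]
\end{lemma}

\begin{proof}
We may use the round metric. Since the distance is bounded, we may also assume that $\eps=\|F_A\|_{3/2}$ is small. Cover $S^3$ by two slightly enlarged hemispheres $U_\pm$. By (B) there are gauges $g_\pm$ for which $a_\pm=A^{g_\pm}$ has $L^3(U_\pm)$ norm at most $C\eps$. On the overlap, $k=g_-^{-1}g_+$ satisfies $dk=ka_+-a_-k$.

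By Fubini's theorem, some sphere of latitude $\Sigma$ in the middle half of the overlap has $\|dk\|_{L^3(\Sigma)}\le C\eps$. Morrey's inequality bounds the oscillation of $k$ on $\Sigma$ by $C\eps$. After multiplying $g_-$ on the right by a constant, we may thus write $k|_\Sigma=\exp\xi$ with $\|\xi\|_{W^{1,3}(\Sigma)}\le C\eps$. Extend $\xi$ below $\Sigma$ using a cutoff in the latitude. The map $g$ equal to $g_+$ above $\Sigma$ and to $g_-\exp\xi$ below it is Lipschitz, and $\|A^g\|_3\le C\eps$. Approximate $g$ uniformly and in $W^{1,3}$ by smooth gauge transformations. Then \eqref{eq:cs} and \eqref{eq:cs-rules} give $\dist(\cs(A),2\pi^2\Z)\le C\eps^2$.
\end{proof}

The second consequence lets us take weak limits in a fixed gauge. For $A\in L^2$, the curvature $dA+A\wedge A$ is defined as a distribution.

\begin{lemma}[Lower semicontinuity]\label{lem:lsc}
Let $A_j$ be smooth connections on $S^3$ converging weakly in $L^2$ to $A$, with $\liminf\|F_{A_j}\|_{3/2}<\infty$. Then $F_A\in L^{3/2}$ and $\|F_A\|_{3/2}\le\liminf\|F_{A_j}\|_{3/2}$.
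\end{lemma}

\begin{proof}
Pass to a subsequence realizing the lower limit, along which $F_{A_j}\rightharpoonup F$ in $L^{3/2}$ and the measures $|F_{A_j}|^{3/2}dV$ converge weakly. It suffices to show that $F_A=F$.

The limit measure has finitely many atoms above any positive threshold. Hence every point outside a finite set $E$ lies in a ball $U$ on which (B) applies for all large $j$. On $U$ write $A_j=a_j^{g_j}$, with $a_j$ bounded in $W^{1,3/2}$. Then $dg_j=g_jA_j-a_jg_j$ is bounded in $L^2$. Along a further subsequence, $a_j\to a$ weakly in $W^{1,3/2}$ and strongly in $L^2$, while $g_j\to g$ weakly in $W^{1,2}$ and almost everywhere. It follows that $F_{a_j}\rightharpoonup F_a$ in $L^{3/2}$ and, since $|g_j|=1$, that
\[
F=g^{-1}F_ag,\qquad A=\omega+b,\quad\text{where }\omega=g^{-1}dg,\quad b=g^{-1}ag .
\]
The product rule gives $d\omega=-\omega\wedge\omega$ and $db=g^{-1}(da)g-\omega\wedge b-b\wedge\omega$, with all terms in $L^1$. Thus $F_A=g^{-1}F_ag=F$ on $U$.

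We have shown that $dA=F-A\wedge A$ away from $E$. Here $A\in L^2$ and the right side is in $L^1$. In dimension three, the standard cutoffs that remove shrinking balls about $E$ have gradients tending to zero in $L^2$. The identity therefore holds on all of $S^3$.
\end{proof}

\subsection{Instantons of charge one}

Write $S^4=\HH\cup\{\infty\}$, with cylindrical coordinates $y=e^tx$, $(t,x)\in\R\times S^3$. The group $\Gamma$ acts on $S^4$, freely away from the poles $0$ and $\infty$. We shall use metrics
\begin{equation}\label{eq:G}
G=(\cosh t)^{-2}\,(n^2dt^2+q_t),
\end{equation}
where $n(t,x)>0$, and where $n=1$ and $q_t=g_{\rm rd}$ for large $|t|$. Near the poles these coincide with the round metric $G_{\rm rd}$. An \emph{instanton} is an anti-self-dual connection. We orient $S^4$ so that, for a connection $A(t)$ with no $dt$ component, the instanton equation of \eqref{eq:G} is
\begin{equation}\label{eq:asd}
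\dot A=n\,{*_{q_t}F_A}.
\end{equation}

Let $P$ be the $SU(2)$ bundle that is trivial over $\HH$ and over $S^4\setminus\{0\}$, with fiber coordinates related by $v_\infty=xv_0$. The formulas $v_0\mapsto rv_0$ and $v_\infty\mapsto lv_\infty$ lift each $\gamma$ to $P$, up to sign. Thus $\Gamma$ acts on connections on $P$ and on forms with values in the adjoint bundle. In the first trivialization put
\[
\bA_\lambda=\frac{|y|^2}{\lambda^2+|y|^2}\,\theta,\qquad\lambda>0.
\]
These are the standard instantons for $G_{\rm rd}$, as one checks from \eqref{eq:model}, and they are $\Gamma$-invariant. The bundle $P$ has charge one.

Let $\mathcal B$ be the space of $W^{3,2}$ connections on $P$ modulo $W^{4,2}$ gauge transformations. Every connection on $P$ is irreducible, because $P$ is nontrivial and $H^2(S^4;\Z)=0$.

\begin{itemize}
\item[(C)] \emph{Slices} \cite[\S4.2]{DK}. The space $\mathcal B$ is a Hilbert manifold. For each $\bA$, the map $a\mapsto[\bA+a]$ is a chart on a small ball in $\ker d_\bA^*$, and the size of these charts is locally uniform in $[\bA]$. We define the adjoint and the Sobolev norm using $G_{\rm rd}$ and $\bA$.

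\item[(D)] \emph{Energy and compactness} \cite[\S\S2.1, 4.4]{DK}. For any metric $G$, an instanton on $P$ has energy $\int|F_\bA|_G^2\,dV_G=4\pi^2$ in the quaternion norm. If $G_j\to G$ smoothly and $\bA_j$ is a $G_j$-instanton on $P$, then along a subsequence either $[\bA_j]$ converges in $\mathcal B$, or the energy measures converge to a mass concentrated at a single point.

\item[(E)] \emph{The round moduli space} \cite{AHS}. The gauge classes of $G_{\rm rd}$-instantons on $P$ are the translates of the $\bA_\lambda$. They form the manifold $\HH\times(0,\infty)$ of centers and scales. At each of them, $d_\bA^+$ maps $\ker d_\bA^*$ onto the self-dual forms, and its kernel is the tangent space of this manifold.

\item[(F)] \emph{Mod-two degree} \cite{Sm}. Let $X$ be a Hilbert manifold and $\Psi$ a smooth section of a Hilbert bundle over $[0,1]\times X$. Suppose that the zero set is compact and that the linearization is Fredholm at every zero. If $\Psi(0,\cdot)$ has exactly one zero, and its linearization there is invertible, then $\Psi(1,\cdot)$ has a zero.
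\end{itemize}

Statement (F) is Smale's argument in the form for sections. If there were no zero over $1$, one would add a small generic combination of finitely many sections that span the cokernels and vanish over $0$ and $1$. Near the old zero set, the component through the given zero would then be a compact one-manifold with a single boundary point.

\section{Harmonic spinors and the lower bound}\label{sec:lower}

Assume throughout this section that $Y_\Gamma>0$. We begin with a twisted form of Hijazi's inequality. The spinor is not required to have any symmetry; invariance of the potential is enough.

\begin{lemma}[Twisted Hijazi inequality]\label{lem:hijazi}
Let $A$ be a smooth equivariant connection and $f$ a smooth invariant real function. If $D_A\psi=f\psi$ has a nonzero solution, then
\[
Y_\Gamma\le4\sqrt3\,\|F_A\|_{3/2}+\tfrac83\|f\|_3^2 .
\]
\end{lemma}

\begin{proof}
Put $\rho=|\psi|^2$ and $V=4\sqrt3\,|F_A|+\frac83f^2$. The connection $\nabla'_i=\nabla_i+\frac f3e_i$ is metric, and the equation for $\psi$ gives
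\[
\sum_ie_i\nabla'_i\psi=0,\qquad|\nabla'\psi|^2=|\nabla\psi|^2-\tfrac13f^2\rho .
\]
The first identity implies $|\nabla_1'\psi|^2\le2|\nabla'_2\psi|^2+2|\nabla'_3\psi|^2$, that is, $|\nabla_1'\psi|^2\le\frac23|\nabla'\psi|^2$. Choosing $e_1$ in the direction of $\nabla\rho$, we obtain
\begin{equation}\label{eq:kato}
|d\rho|^2\le\tfrac83\,\rho\,|\nabla'\psi|^2 .
\end{equation}
Multiplication by $df$ is skew-adjoint, so $\operatorname{Re}\langle D_A^2\psi,\psi\rangle=f^2\rho$. With $\Delta=\operatorname{div}\nabla$, formula \eqref{eq:dirac} yields
\begin{equation}\label{eq:bochner}
\tfrac12\Delta\rho\ge|\nabla\psi|^2+\Bigl(\frac{R_q}4-\sqrt3\,|F_A|-f^2\Bigr)\rho
=|\nabla'\psi|^2+\tfrac14(R_q-V)\rho .
\end{equation}

For $\delta>0$ let $\phi=(\rho+\delta)^{1/4}$. By \eqref{eq:kato} and \eqref{eq:bochner},
\[
8\phi\Delta\phi=\frac2{\sqrt{\rho+\delta}}\Bigl(\Delta\rho-\frac{3|d\rho|^2}{4(\rho+\delta)}\Bigr)\ge\frac{(R_q-V)\rho}{\sqrt{\rho+\delta}} .
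\]
Integration gives
\[
\int\bigl(8|d\phi|^2+(R_q-V)\phi^2\bigr)\le\delta\int\frac{R_q-V}{\sqrt{\rho+\delta}}\le C\sqrt\delta,
\]
while $\int\phi^2\ge\int|\psi|>0$. Hence the lowest eigenvalue of $-8\Delta+R_q-V$ is nonpositive. Its positive eigenfunction $v$ is unique up to scale, and is invariant because $V$ is. By \eqref{eq:YGamma} and H\"older's inequality,
\[
Y_\Gamma\|v\|_6^2\le\int Vv^2\le\|V\|_{3/2}\|v\|_6^2 .
\]
The triangle inequality for $\|V\|_{3/2}$ completes the proof.
\end{proof}

A single harmonic spinor now constrains the curvature of every other equivariant connection.

\begin{proposition}[Curvature near a harmonic spinor]\label{prop:barrier}
Let $A_0$ and $A$ be smooth equivariant connections with $\ker D_{A_0}\ne0$. Then
\begin{equation}\label{eq:barrier}
4\sqrt3\,\|F_A\|_{3/2}\ge Y_\Gamma-8\|A-A_0\|_3^2 .
\end{equation}
\end{proposition}

\begin{proof}
Take $0\ne\psi_0\in\ker D_{A_0}$. For $\delta>0$ the function $w=(3|A-A_0|^2+\delta)^{1/2}$ is smooth, positive, and invariant, and $|D_A\psi_0|\le w|\psi_0|$ by \eqref{eq:dirac}. Thus the self-adjoint elliptic operator $H=w^{-1/2}D_Aw^{-1/2}$ satisfies
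\[
\|H(w^{1/2}\psi_0)\|_2\le\|w^{1/2}\psi_0\|_2 ,
\]
so it has an eigenvalue $\mu\in[-1,1]$. Equivalently, $D_A\psi=\mu w\psi$ has a nonzero solution. Apply Lemma~\ref{lem:hijazi} with $f=\mu w$ and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By (A) and Lemma~\ref{lem:degree}, there is $t_0$ with $\ker D_{A(t_0)}\ne0$. Let $s(t)=\int_{t_0}^t\|\dot A\|_3$ be the signed arclength. Since $\|A(t)-A(t_0)\|_3\le|s(t)|$, Proposition~\ref{prop:barrier} gives
\[
4\sqrt3\,\|F_{A(t)}\|_{3/2}\ge Y_\Gamma-8s(t)^2 .
\]
Both endpoints are flat. The range of $s$ therefore contains $[-s_0,s_0]$, where $s_0=(Y_\Gamma/8)^{1/2}$, and
\[
\mathcal L(A)\ge\frac1{4\sqrt3}\int_{-s_0}^{s_0}(Y_\Gamma-8s^2)\,ds
=\frac{Y_\Gamma s_0}{3\sqrt3}=\Bigl(\frac{Y_\Gamma}6\Bigr)^{3/2}.\qedhere
\]
\end{proof}

\begin{remark}
For the round metric, the path $s\theta$, $0\le s\le1$, has length $2\pi^2$ by \eqref{eq:model}. With $A_0=\theta/2$, inequality \eqref{eq:barrier} reduces along this path to the identity $24s(1-s)=6-24(s-\frac12)^2$.
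\end{remark}

\section{Equivariant instanton continuation}\label{sec:continuation}

Call an instanton on $P$ \emph{balanced} if half of its energy lies in the hemisphere $\{|y|\le1\}$. We need a balanced invariant instanton for a metric that depends on the instanton itself. As long as this dependence passes through finitely many parameters, it only adds finitely many equations to the degree argument.

\begin{proposition}[Instantons with coupled parameters]\label{prop:instanton}
Let $G_z$, $z\in\R^m$, be a smooth family of smooth $\Gamma$-invariant metrics on $S^4$, and let $\Phi:\mathcal B\to\R^m$ be smooth and bounded. Then there are $z\in\R^m$ and a smooth, invariant, balanced $G_z$-instanton $\bA$ on $P$ with $z=\Phi([\bA])$.
\end{proposition}

\begin{proof}
\emph{1. The space of invariant connections.}
Let $\mathcal B_\Gamma\subset\mathcal B$ be the set of classes of invariant connections. At an invariant connection, the chart (C) intertwines the action of $\Gamma$ on $\mathcal B$ with its linear action on the slice. Every fixed class in that chart is therefore represented by an invariant connection. Consequently $\mathcal B_\Gamma$ is a submanifold, modelled on the invariant parts of the slices. It is also closed. Indeed, a limit of classes of invariant connections $\bA_j$ is fixed by $\Gamma$, and it lies in the chart at $\bA_j$ for large $j$.

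\smallskip\noindent\emph{2. The equations.}
For $s\in[0,1]$ put $G=(1-s)G_{\rm rd}+sG_z$. Consider, for $([\bA],z)\in\mathcal B_\Gamma\times\R^m$, the system
\begin{equation}\label{eq:system}
F_\bA^{+,G}=0,\qquad
\int_{|y|\le1}|F_\bA|_G^2\,dV_G=2\pi^2,\qquad
z=s\,\Phi([\bA]).
\end{equation}
It defines a smooth section of the bundle whose fiber consists of the invariant self-dual adjoint-valued $W^{2,2}$ forms, together with $\R\oplus\R^m$. The operator $d_\bA^*\oplus d_\bA^{+,G}$ is elliptic and commutes with $\Gamma$, so it is Fredholm between the invariant subspaces. The remaining equations and variables are finite in number. Thus the linearization of \eqref{eq:system} is Fredholm.

\smallskip\noindent\emph{3. Compactness.}
Along a sequence of solutions $(s,z)$ is bounded, so a subsequence of the metrics converges smoothly. Suppose that the energy concentrates at a point, as in (D). The energy measures are invariant, so this point is a pole. The energy in $\{|y|\le1\}$ then tends to $0$ or $4\pi^2$, contrary to the second equation. By (D) and Step~1, the solution set is compact.

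\smallskip\noindent\emph{4. The round solution.}
Let $s=0$, so that $z=0$. The group acts on the moduli space in (E) by rotating the center, and $0$ is its only fixed vector. Hence the invariant solutions of the first equation are the classes $[\bA_\lambda]$. Averaging over $\Gamma$ shows that $d^+_{\bA_\lambda}$ remains surjective between invariant subspaces, and its kernel there is the scale direction. By \eqref{eq:model}, the energy of $\bA_\lambda$ in $\{|y|\le1\}$ is $4\pi^2(3p^2-2p^3)$, with $p=(1+\lambda^2)^{-1}$. This equals $2\pi^2$ only at $\lambda=1$, where its derivative is nonzero.

Thus \eqref{eq:system} has exactly one solution at $s=0$, with invertible linearization. By (F) it has a solution at $s=1$. Represent this solution in the slice at a nearby smooth invariant connection. The representative is invariant by Step~1 and smooth by elliptic regularity.
\end{proof}

We next read such an instanton as a path of connections on $S^3$.

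\begin{lemma}[Radial gauge]\label{lem:radial}
Let $\bA$ be a smooth, invariant, balanced instanton for an invariant metric \eqref{eq:G}. On $\R\times S^3$ it is gauge equivalent to a smooth path $A(t)$ of equivariant connections that solves \eqref{eq:asd} and has smooth limits
\[
A(-\infty)=0,\qquad A(+\infty)=u^{-1}du,
\]
with $u$ smooth and equivariant. The function $c(t)=\cs(A(t))$ satisfies
\begin{equation}\label{eq:energy}
\dot c=\int_{S^3}n|F_A|_{q_t}^2\,dV_{q_t},\qquad
c(-\infty)=0,\quad c(0)=\pi^2,\quad c(+\infty)=2\pi^2 .
\end{equation}
\end{lemma}

\begin{proof}
Replace the two trivializations of $P$ by those obtained from radial parallel transport out of the poles. Since $\Gamma$ preserves $\bA$ and permutes the rays, it still acts on the fiber coordinates by $r$ and by $l$. The new transition function $u$ is therefore equivariant. Neither connection form has a $dt$ component, so $u$ is independent of $t$. Each form is smooth at its pole, which gives the limits.

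The formula for $\dot c$ follows from \eqref{eq:cs-rules} and \eqref{eq:asd}. By \eqref{eq:asd} the energy measure is $2n|F_A|_{q_t}^2\,dt\,dV_{q_t}$. The stated values of $c$ now follow from (D) and the balancing condition.
\end{proof}

\section{Construction of short paths}\label{sec:paths}

With $\kappa$ as in Lemma~\ref{lem:loj}, put
\[
T=8/\kappa,\qquad Z=[-T,T]\times S^3 .
\]
Fix a smooth family of invariant metrics $q_t$ equal to $q$ for $|t|\le T+1$ and to $g_{\rm rd}$ for $|t|\ge T+2$. Constants $C$ in this section depend only on these choices.

\subsection{Adapting the metric to the curvature}

We choose $n$ on $Z$ to be an averaged version of $|F_A|^{-1/2}$. The energy identity then bounds the curvature in $L^{3/2}$ and, in a weak sense, the velocity in $L^3$. Lemma~\ref{lem:loj} shows that almost nothing happens outside $Z$.

\begin{proposition}[Approximate paths]\label{prop:approx}
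There are smooth paths $A_\eps(t)$, $|t|\le T$, of equivariant connections and smooth equivariant maps $u_\eps$ such that, along a sequence $\eps\to0$:
\begin{enumerate}
\item[(i)] $\limsup\int_Z|F_{A_\eps(t)}|^{3/2}\le2\pi^2$;
\item[(ii)] $\dot A_\eps$ is bounded in $L^2(Z)$, and every continuous invariant function $\varphi\ge0$ on $\R\times S^3$ supported in $Z$ satisfies
\[
\limsup\int_Z\varphi\,|\dot A_\eps|\le(2\pi^2)^{1/3}\|\varphi\|_{L^{3/2}(Z)};
\]
\item[(iii)] $\|A_\eps(-T)\|_2\to0$ and $\|A_\eps(T)-u_\eps^{-1}du_\eps\|_2\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{1. Choice of the instanton.}
Let $0<\eps<1$. Choose nonzero smooth functions $\chi_1,\dots,\chi_m\ge0$ on $\R\times M$, with supports of diameter at most $\eps$ contained in $\{|t|\le T+\eps\}$, whose sum is at most one and equals one for $|t|\le T$. Lift them to $\R\times S^3$, and put
\[
\chi_0=1-\sum_i\chi_i,\qquad v_i=\int\chi_i,\qquad n_z=\chi_0+\sum_ie^{z_i}\chi_i .
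\]
Here and below $i$ runs from $1$ to $m$. Note that $\sum v_i\le C$. Let $G_z$ be the metric \eqref{eq:G} with $n=n_z$.

For a connection $\bA$ on $P$, let $F$ denote the restriction of its curvature to the slices $\{t\}\times S^3$, and set
\[
\beta_i=\Bigl(\eps^2+\frac1{v_i}\int\chi_i|F|^2\Bigr)^{1/2}.
\]
These are smooth functions on $\mathcal B$. Let $K=\max_i(1+2\pi^2/v_i)^{2/3}$. Choose a smooth, bounded, nondecreasing function $\tau$ on $(0,\infty)$ such that $\tau(\beta)\le\beta$, with equality for $\beta\le K$. Apply Proposition~\ref{prop:instanton} to $\Phi_i=-\frac12\log\tau(\beta_i)$, and then apply Lemma~\ref{lem:radial}. We obtain $A=A_\eps$, $u_\eps$, and $c_\eps$, with
\[
n=\chi_0+\sum_in_i\chi_i,\qquad n_i=\tau(\beta_i)^{-1/2}\ge\beta_i^{-1/2}.
\]
Since $\beta_i\ge\eps$,
\begin{equation}\label{eq:cell}
v_i\beta_i^{3/2}=\beta_i^{-1/2}\Bigl(v_i\eps^2+\int\chi_i|F|^2\Bigr)\le v_i\eps^{3/2}+\int n_i\chi_i|F|^2 .
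\end{equation}
The last integral is at most $2\pi^2$ by \eqref{eq:energy}. Hence $\beta_i\le K$, the truncation is inactive, and $n_i=\beta_i^{-1/2}$. Summing \eqref{eq:cell} gives
\begin{equation}\label{eq:total}
\sum_iv_i\beta_i^{3/2}\le2\pi^2+C\eps^{3/2}.
\end{equation}

\smallskip\noindent\emph{2. Curvature and velocity.}
H\"older's inequality gives
\begin{equation}\label{eq:holder}
\int\chi_i|F|^p\le v_i\beta_i^p,\qquad1\le p\le2 .
\end{equation}
With $p=3/2$, this and \eqref{eq:total} prove (i).

For $|t|\le T+1$ we have $|\dot A|=n|F|$, and $n^2\le\chi_0+\sum n_i^2\chi_i$ by convexity. Using $\chi_0\le n$, we find
\begin{equation}\label{eq:L2}
\int_{|t|\le T+1}|\dot A|^2\le2\pi^2+\sum_iv_i\beta_i\le C .
\end{equation}
For $\varphi$ as in (ii), let $\varphi_i$ be its maximum on $\supp\chi_i$. By \eqref{eq:holder} with $p=1$,
\[
\int_Z\varphi|\dot A|\le\sum_iv_i\varphi_i\beta_i^{1/2}
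\le\Bigl(\sum_iv_i\varphi_i^{3/2}\Bigr)^{2/3}\Bigl(\sum_iv_i\beta_i^{3/2}\Bigr)^{1/3}.
\]
Since $\varphi$ descends to a uniformly continuous function on $\R\times M$, we have $\sum v_i\varphi_i^{3/2}\to\int_Z\varphi^{3/2}$ as $\eps\to0$. Together with \eqref{eq:total}, this proves (ii).

\smallskip\noindent\emph{3. The energy outside $Z$ tends to zero.}
Let $-T<a<b<T$. Sum \eqref{eq:cell} over those $i$ for which $\supp\chi_i$ meets $[a,b]\times S^3$. Lemma~\ref{lem:loj}, \eqref{eq:holder}, and \eqref{eq:energy} give
\[
\kappa\int_a^b\min\{c_\eps,2\pi^2-c_\eps\}^{3/4}\,dt
\le\int_a^b\|F\|_{3/2}^{3/2}\,dt
\le c_\eps(b+\eps)-c_\eps(a-\eps)+C\eps^{3/2}.
\]
By Helly's theorem, along a sequence $\eps\to0$ the functions $c_\eps$ converge pointwise to a nondecreasing function $c$, with $c(0)=\pi^2$. Pass to the limit when $a$ and $b$ are continuity points of $c$, and differentiate. This gives
\[
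c'\ge\kappa\min\{c,2\pi^2-c\}^{3/4}\quad\text{almost everywhere on }(-T,T).
\]
If $c(-T)>0$, the nondecreasing function $c^{1/4}$ has derivative at least $\kappa/4$ almost everywhere on $(-T,0)$. Then $\sqrt\pi=c(0)^{1/4}\ge\kappa T/4=2$, which is false. Hence $c_\eps(-T)\to0$. The same argument for $2\pi^2-c$ on $(0,T)$ shows that $c_\eps(T)\to2\pi^2$.

\smallskip\noindent\emph{4. The endpoints.}
We use the \L ojasiewicz--Simon length argument \cite{Si}. For $t\le-T-\eps$ we have $n=1$ and $c_\eps\le\pi^2$. The metrics $q_t$ are uniformly equivalent to $q$, so Lemma~\ref{lem:loj} gives
\[
\dot c_\eps=\|\dot A\|_{L^2(q_t)}\|F\|_{L^2(q_t)}\ge C^{-1}\|\dot A\|_2\,\sqrt{c_\eps}.
\]
On any initial interval where $c_\eps$ vanishes, $\dot A$ vanishes too. Integration from $-\infty$ therefore yields $\|A(-T-\eps)\|_2\le C\sqrt{c_\eps(-T)}$. By \eqref{eq:L2}, $\|A(-T)-A(-T-\eps)\|_2\le C\sqrt\eps$. Thus $\|A_\eps(-T)\|_2\to0$. Integrating from $+\infty$, with $2\pi^2-c_\eps$ in place of $c_\eps$, proves the other half of (iii).
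\end{proof}

\subsection{Passing to the limit}

It remains to take a weak limit and smooth it. We need not exclude concentration or track the degree of $u_\eps$. The only property of the terminal map required in an admissible path is equivariance, and this survives weak convergence.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\emph{1. The weak limit.}
By (ii) and (iii), the paths $A_\eps$ are bounded in $W^{1,2}([-T,T];L^2)$. Pass to a weakly convergent subsequence, with limit $A$. Then $A_\eps(t)\rightharpoonup A(t)$ in $L^2$ for every $t$, each $A(t)$ is equivariant, and $A(-T)=0$.

The bound in (ii) passes to $\dot A$ by weak lower semicontinuity. Since $|\dot A|$ is invariant, duality gives the first of the inequalities
\begin{equation}\label{eq:limit}
\int_Z|\dot A|^3\le2\pi^2,\qquad\int_Z|F_{A(t)}|^{3/2}\le2\pi^2 .
\end{equation}
The second follows from (i), Fatou's lemma, and Lemma~\ref{lem:lsc}. In particular $A$ is absolutely continuous in $L^3$, and its spatial exterior derivative $dA=F_A-A\wedge A$ belongs to $L^{3/2}(Z)$.

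By (iii), the maps $u_\eps$ are bounded in $W^{1,2}$. A subsequence converges weakly and almost everywhere to an equivariant map $u:S^3\to S^3$, and $A(T)=u^{-1}du$. As $A(T)\in L^3$, we have $u\in W^{1,3}$.

\smallskip\noindent\emph{2. Smoothing.}
Let $\eta_\delta$ be a standard radial mollifier of scale $\delta$ at the identity of $SO(4)$, for a bi-invariant metric. On functions and forms put
\[
S_\delta\omega=\int_{SO(4)}\eta_\delta(g)\,g^*\omega\,dg .
\]
These smoothing operators commute with $d$ and with pullback by $\Gamma$. On $L^p$, $1\le p<\infty$, they are uniformly bounded and converge strongly to the identity.

We approximate $u$ as in Schoen--Uhlenbeck \cite{SU}. The value $S_\delta u(x)$ is an average over a ball of radius $C\delta$, with kernel at most $C\delta^{-3}$. Since $|u|=1$, Poincar\'e's inequality gives
\[
\bigl|1-|S_\delta u(x)|\bigr|\le C\|du\|_{L^3(B(x,C\delta))},
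\]
and the right side tends to zero uniformly in $x$. For small $\delta$, the maps $w_\delta=S_\delta u/|S_\delta u|$ are thus smooth and equivariant, and they converge to $u$ in $W^{1,3}$. Set
\[
b_\delta=w_\delta^{-1}dw_\delta-S_\delta A(T).
\]
Then $b_\delta\to0$ in $L^3$. Both $w_\delta^{-1}dw_\delta$ and $A(T)$ satisfy $d\omega=-\omega\wedge\omega$, so also $db_\delta\to0$ in $L^{3/2}$.

The paths
\[
A^\delta(t)=S_\delta A(t)+\frac{t+T}{2T}\,b_\delta
\]
run from $0$ to $w_\delta^{-1}dw_\delta$ and are admissible. As $\delta\to0$, we have $A^\delta\to A$ and $\dot A^\delta\to\dot A$ in $L^3(Z)$, and $dA^\delta\to dA$ in $L^{3/2}(Z)$. Hence $F_{A^\delta}\to F_A$ in $L^{3/2}(Z)$. H\"older's inequality in $t$ and \eqref{eq:limit} now give
\[
\limsup_{\delta\to0}\mathcal L(A^\delta)\le\|F_A\|_{L^{3/2}(Z)}\|\dot A\|_{L^3(Z)}\le(2\pi^2)^{2/3}(2\pi^2)^{1/3}=2\pi^2 .\qedhere
\]
\end{proof}

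\section{Proof of the sharp Yamabe bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that $Y(S^3)=6(2\pi^2)^{2/3}$ \cite{Au,LP}. The asserted inequality is clear when $Y(M,[h])\le0$. Otherwise $Y_\Gamma>0$, and Theorems~\ref{thm:lower} and~\ref{thm:upper} give $(Y_\Gamma/6)^{3/2}\le2\pi^2$. Therefore
\[
Y(M,[h])=N^{-2/3}Y_\Gamma\le N^{-2/3}Y(S^3).
\]

If $h$ is round, \eqref{eq:YGamma} is the infimum of the round Yamabe quotient over a subspace of $H^1(S^3)$. Hence $Y_\Gamma\ge Y(S^3)$, and equality holds. The supremum over all conformal classes is therefore $\sigma(M)=N^{-2/3}Y(S^3)$.
\end{proof}

\end{document}
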